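\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\title{Conformal invariance of planar super-Brownian motion\\ at a fixed time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Evans and Perkins, the null sets of a superdiffusion at a fixed time depend neither on the time nor on the initial state. We determine how they depend, in the plane, on the motion and on the branching rate.

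We show that planar super-Brownian motion at a fixed time is conformally invariant up to equivalence of laws, although its log-Laplace equation has no such symmetry. More generally, two planar superdiffusions with diffusion matrices $a,a'$ and quadratic branching rates $\beta,\beta'$ have equivalent fixed-time laws if and only if $a/\beta=a'/\beta'$. In isothermal coordinates, each has exactly the same almost sure properties as super-Brownian motion. In every dimension $d\geq3$ the invariance fails: a M\"obius map which is not a similarity produces a singular law.

The proof compares the processes along the finite-horizon skeleton. Its main ingredient is an integration by parts formula for M\"obius flows, whose score is square integrable in the plane because of an entropy estimate.

\medskip\noindent\emph{MSC 2020:} Primary 60J68, 60G30; secondary 60J80, 60G57.

\noindent\emph{Keywords:} Super-Brownian motion, skeletal decomposition, conformal invariance, absolute continuity.
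\end{abstract}

\section{Introduction}

Let $\M$ be the space of finite measures on $\R^d$, and let $\M_c(D)$ consist of those with compact support in the open set $D$. The subject of this article is the superdiffusion $X=(X_t,t\geq0)$ with quadratic branching. This is the $\M$-valued Markov process whose laws $\P_\mu$ satisfy
\[
\E_\mu[\e^{-\ip{X_t}{g}}]=\e^{-\ip{\mu}{V_tg}}
\]
for bounded $g\geq0$, where $u_t=V_tg$ solves
\begin{equation}\label{loglap}
\partial_tu=\tfrac12\sum_{i,j}a_{ij}\partial_i\partial_ju+b\cdot\nabla u+\alpha u-\beta u^2,\qquad u_0=g.
\end{equation}
Throughout, the coefficients are smooth functions of $x$, bounded together with all their derivatives, $a$ is uniformly elliptic, and $\inf\beta>0$. Initial states are non-zero.

We call $X$ \emph{normalised} if $\alpha=0$ and $\beta=1$, and \emph{super-Brownian motion} if in addition $a=I$ and $b=0$. The excursion measures are denoted by $\N_x$, so that $\N_x[1-\e^{-\ip{X_t}{g}}]=V_tg(x)$, and $\N_\mu=\int\mu(\dd x)\N_x$. We write $p_t$ and $P_t$ for the Brownian kernel and semigroup. General references are \cite{LG,Per}. Three parts of the classical theory form the background to our results.

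\medskip\noindent{\bf The spine.} Size-biasing super-Brownian motion produces a Brownian line of descent $(B,\Pi_x)$, from which excursions immigrate at rate $2$. In terms of Laplace functionals,
\begin{equation}\label{spine}
\N_x\big[\ip{X_r}{f}\e^{-\ip{X_t}{g}}\big]=\Pi_x\Big[f(B_r)\exp\Big(-2\int_0^rV_{t-r'}g(B_{r'})\,\dd r'\Big)\Big],\qquad 0<r\leq t.
\end{equation}

\medskip\noindent{\bf The finite-horizon skeleton.} The individuals with descendants at time $t$ form a branching particle system; see \cite{DP,DLG,EW}. Fekete, Fontbona and Kyprianou \cite{FFK1,FFK2} describe skeletal decompositions by coupled stochastic differential equations, and show how this skeleton turns into the spine as the horizon recedes. We shall use it close to the horizon.

Suppose that $X$ is normalised, with spatial motion $\xi$, and call the time left before the horizon the \emph{depth}. We have $\N_x(X_t\neq0)=1/t$. A random measure with law $Q^\xi_{x,t}=\N_x(X_t\in\cdot\,|\,X_t\neq0)$ is called a \emph{cluster}. Its skeleton, whose law we denote by $\mathbf P_{x,t}$, starts with one particle at $x$ at depth $t$. Particles move as independent copies of $\xi$ and split in two at rate $1/s$ when at depth $s$. The number $N$ of particles at depth $s$ is geometric with mean $t/s$. Their positions $x_1,\dots,x_N$ satisfy
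\begin{align}
\mathbf E_{x,t}\Big[\prod_i(1-sg(x_i))\Big]&=1-tV_{t-s}g(x),\qquad 0\leq g\leq 1/s,\label{gf}\\
\mathbf E_{x,t}\big[Q^\xi_{x_1,s}*\dots*Q^\xi_{x_N,s}\big]&=Q^\xi_{x,t}.\label{skel}
\end{align}
The cluster is the almost sure limit of $s\sum_i\delta_{x_i}$ as $s\downarrow0$. Under $\P_\mu$ or $\N_\mu$, given $(X_r,r\leq t-s)$, the particles at depth $s$ form a Poisson process with intensity $X_{t-s}/s$, and they carry independent clusters whose sum is $X_t$. We omit $\xi$ from the notation when it is Brownian motion.

\medskip\noindent{\bf Absolute continuity.} Evans and Perkins \cite{EP} compared superprocesses which have the same dynamics and different initial states. In our setting their theorem says that the laws of $X_t$ under $\P_\mu$ are equivalent for all $t>0$ and all $\mu$. Dawson's Girsanov theorem (\cite{Daw}, \cite[Section IV.1]{Per}) says that a change of $\alpha$ gives an equivalent law on any bounded time interval. No theorem on path space can change $\beta$, since $\beta$ is read off from the quadratic variation.

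For some stochastic partial differential equations, fixed-time laws have been shown to be more flexible than laws on path space; see \cite{MS,MRS}, and \cite{EFK} for a related result on the linear heat equation. Those results compare with a Gaussian field. Here $X_t$ is a singular measure when $d\geq2$, and there is no Gaussian law to compare with.

\bigskip

One of the stated motivations of \cite{FFK1} is the use of skeletons to transfer results to measure-valued processes. Our aim is to settle the transfer problem for fixed-time properties in the plane. We find exactly when two superdiffusions have the same almost sure properties, and we reduce all of them to super-Brownian motion. The answer contains a symmetry which, to our knowledge, has not been observed before: planar super-Brownian motion satisfies a version of L\'evy's theorem on the conformal invariance of the Brownian path.

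\section{Main results}

There are three results: conformal invariance in the plane, the classification of planar superdiffusions, and the failure of the invariance in higher dimensions.

For a conformal map $\phi$ with local dilation factor $|\phi'|$, define the action on measures by
\begin{equation}\label{action}
\ip{\phi\cdot\nu}{g}=\int g(\phi(x))\,|\phi'(x)|^2\,\nu(\dd x).
\end{equation}
This is the rule obeyed by the occupation measure of planar Brownian motion. By scaling, a similarity $\phi$ sends a cluster with law $Q_{x,s}$ to one with law $Q_{\phi(x),|\phi'|^2s}$, in any dimension.

\begin{theorem}\label{T1}
Let $X$ be super-Brownian motion in $\R^2=\C$, and let $\phi:D\to D'$ be a conformal bijection between open sets. Fix $t,t'>0$ and initial states $\mu,\mu'$.
\begin{description}
\item[(i)] For every Borel set $E\subset\M_c(D')$,
\[
\P_\mu\big(X_t\in\M_c(D),\ \phi\cdot X_t\in E\big)=0\quad\Longleftrightarrow\quad\P_{\mu'}(X_{t'}\in E)=0.
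\]
\item[(ii)] Let $O$ be open with compact closure in $D$. Then $\phi\cdot(X_t|_O)$ under $\P_\mu$ and $X_{t'}|_{\phi(O)}$ under $\P_{\mu'}$ have equivalent laws. In particular, so do the random sets $\phi(O\cap\supp X_t)$ and $\phi(O)\cap\supp X_{t'}$.
\end{description}
\end{theorem}

In L\'evy's theorem, a conformal map is absorbed by a change of clock. That argument does not apply here. Each line of descent would acquire its own clock, so the population alive at time $t$ would no longer be a population alive at a single time.

For a general planar superdiffusion, put
\[
A(x)=a(x)/\beta(x).
\]
The existence theorem for isothermal coordinates \cite{AB,AIM} provides a smooth diffeomorphism $\Phi$ of $\R^2$ and a smooth function $\rho>0$ such that $D\Phi\,A\,D\Phi^{\top}=\rho I$.

\begin{theorem}\label{T2}
Let $X$ and $X'$ be planar superdiffusions, with arbitrary initial states and with matrix fields $A$ and $A'$. Let $t,t'>0$.
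\begin{description}
\item[(i)] The law of $\Phi_*(\rho X_t)$ is equivalent to that of super-Brownian motion at time $1$.
\item[(ii)] The laws of $X_t$ and $X'_{t'}$ are equivalent if and only if $A=A'$ everywhere. In general, they are mutually singular on the set of measures which charge $\{A\neq A'\}$.
\end{description}
\end{theorem}

So motion and reproduction may be speeded up by a common factor, varying from place to place, without changing any almost sure property of $X_t$.

Part (i) carries every almost sure fixed-time theorem for planar super-Brownian motion over to variable coefficients. For example, Le Gall and Perkins \cite{LGP} proved that planar super-Brownian motion is a constant $c_0$ times the Hausdorff measure on its support with gauge $r^2\log(1/r)\log\log\log(1/r)$. This gauge is regularly varying of index $2$. Hence the same holds for every planar superdiffusion, with the same $c_0$, when distances are measured in the Riemannian metric $A^{-1}$. Likewise, Dawson's question of whether the support is totally disconnected (see \cite{PS}) has the same answer for all planar superdiffusions. We do not determine that answer.

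For $d\geq3$, Liouville's theorem says that all conformal maps are M\"obius maps.

\begin{theorem}\label{T3}
Let $X$ be super-Brownian motion in $\R^d$, $d\geq3$, and let $\phi$ be a M\"obius map which is not a similarity. For any initial states and any $t,t'>0$, the laws of $\phi\cdot X_t$ and $X_{t'}$, conditioned to be non-zero, are mutually singular. So are the laws of their supports.
\end{theorem}

\begin{rem}
A given point lies outside $\supp X_t$ almost surely when $d\geq2$; see \cite{DIP}. So $\phi\cdot X_t$ is a well-defined element of $\M_c(\R^d)$ for each M\"obius map $\phi$. We write $\phi\cdot Q$ for the law of $\phi\cdot Y$ when $Y$ has law $Q$. Note also that Theorems \ref{T1} and \ref{T2} assert equivalence of laws, not equality, and that our proofs use the quadratic form of the branching mechanism.
\end{rem}

Section \ref{S3} reduces absolute continuity to an estimate for one small cluster, and explains why the obvious estimate just fails. Section \ref{S4} proves the integration by parts formula which repairs it. Section \ref{S5} deduces Theorem \ref{T1} and Theorem \ref{T2}(i). Sections \ref{S6} and \ref{S7} prove the two singularity statements. The letter $C$ denotes constants which may change from line to line.

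\section{Null sets and the skeleton}\label{S3}

All superdiffusions in this section are normalised. Part (i) of the first lemma is a case of \cite{EP}. We include the short proof.

\begin{lemma}\label{null}
\begin{description}
\item[(i)] The measures $\P_\mu(X_t\in\cdot)$ and $\delta_0+Q^\xi_{x,t}$ have the same null sets for all $\mu$, $x$ and $t>0$. We call these sets $\xi$-null.
\item[(ii)] If two finite measures on $\M$ vanish on $\xi$-null sets, then so does their convolution.
\item[(iii)] For $s\leq1$, the $\mathbf P_{x,s}$-probability that some particle ever reaches distance $\delta$ from $x$ is at most $C\delta^{-6}s^3$. In particular, clusters have compact support.
\end{description}
\end{lemma}

\begin{proof}
(i) Fix $s<t$. At depth $s$ every number $n\geq1$ of particles has positive probability. Given the genealogical tree, their positions have a strictly positive joint density. By \eqref{skel}, a set $E$ is null for either measure if and only if $0\notin E$ and $Q^\xi_{x_1,s}*\dots*Q^\xi_{x_n,s}(E)=0$ for all $n$ and almost all $(x_i)$. This condition does not involve $\mu$, $x$ or $t$.

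(ii) The convolution is absolutely continuous with respect to $\P_{2\mu}(X_t\in\cdot)$.

(iii) There are on average $2^{n+1}$ lines of descent between depths $2^{-n}s$ and $2^{-n-1}s$. By a sixth moment bound, each moves further than $2^{-n/4}\delta/7$ in this period with probability at most $C\delta^{-6}s^32^{-3n/2}$. Now sum over $n\geq0$, noting that $\sum_n2^{-n/4}<7$.
\end{proof}

\begin{lemma}\label{glue}
Let $\xi,\xi'$ be two motions, and let $T:\M_c(D)\to\M$ be measurable and additive. Suppose that, as $s\downarrow0$,
\begin{equation}\label{littleo}
\sup_{E\ \xi'\text{-null}}Q^\xi_{x,s}\big(Y\in\M_c(D),\ TY\in E\big)=o(s),
\end{equation}
locally uniformly in $x\in D$. If $X$ has motion $\xi$, then $\P_\mu(X_t\in\M_c(D),\,TX_t\in E)=0$ for every $\xi'$-null set $E$.
\end{lemma}

\begin{proof}
Fix a compact set $K\subset D$ and a compact neighbourhood $K'\subset D$ of it. Write $X_t=\sum_{i\leq N}Y_i$, where the $Y_i$ are the clusters of the particles $x_i$ at depth $s$. We have $\E_\mu[N]=\ip{\mu}{1}/s$. By Lemma \ref{null}(iii), the probability that $\supp X_t\subset K$ while some $x_i\notin K'$ is $O(s^2)$.

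Condition on positions $x_i\in K'$. The law of $TY_i$ on $\{Y_i\in\M_c(D)\}$ is the sum of a part which vanishes on $\xi'$-null sets and a part of mass $o(s)$. By Lemma \ref{null}(ii), the convolution of the first parts does not charge $E$. Hence
\[
\P_\mu(\supp X_t\subset K,\ TX_t\in E)\leq O(s^2)+\E_\mu[N]\,o(s).
\]
Let $s\downarrow0$ and then $K\uparrow D$.
\end{proof}

We shall verify \eqref{littleo} using the Hellinger distance $H(P,P')=\|\sqrt{\dd P}-\sqrt{\dd P'}\|_2$. We recall its standard properties \cite{LC}. It is the supremum of its values on finite partitions, so $|\sqrt{P(E)}-\sqrt{P'(E)}|\leq H(P,P')$. It decreases under measurable maps and is lower semicontinuous for weak convergence. Its square is jointly convex, subadditive under convolution, and at most $2\sup_E|P(E)-P'(E)|$.

The following heuristic shows where the difficulty lies. A cluster of depth $s$ has diameter of order $\sqrt s$. On this scale a conformal map differs from a similarity by a relative error of order $\sqrt s$. A change of measure on one generation of the skeleton therefore costs $H^2\approx s$. This narrowly misses \eqref{littleo}. Worse, the same total cost is paid again in every later generation, since the number of particles doubles when the depth is halved.

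However, we observe only the sum of the clusters. In the plane, a typical cluster of depth $s$ overlaps with about $\log(1/s)$ others, and these conceal its distortion. The next section shows that the concealment makes the costs summable.

\section{M\"obius perturbations of a cluster}\label{S4}

In this section $X$ is super-Brownian motion and $Q=Q_{0,1}$. Except in Lemma \ref{comm}, the dimension is $2$. The vector fields $v(z)=v_0+v_1z+v_2z^2$ on $\C$ form a real vector space of dimension six, on which we fix a norm $|\cdot|$. The flow $\phi_\theta=\exp(\theta v)$ consists of M\"obius maps.

\begin{prop}\label{score}
There are $S_v\in L^2(Q)$, depending linearly on $v$, such that for all Borel $E\subset\M$ and $\theta\geq0$,
\begin{equation}\label{ibp}
Q(\phi_\theta\cdot Y\in E)=Q(E)+\int_0^\theta Q\big[S_v(Y);\ \phi_{\theta'}\cdot Y\in E\big]\,\dd\theta'.
\end{equation}
\end{prop}

The proof needs three lemmas. The first says that the failure of M\"obius invariance in \eqref{loglap} can be reduced to a term which is both quadratic and a divergence.

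Let $v$ be a vector field on $\R^d$ with $Dv+Dv^\top=\lambda I$, where $\lambda$ is an affine function. The fields above have this property. Put $\gamma=\nabla\lambda$ and $\partial_\gamma=\gamma\cdot\nabla$. The infinitesimal form of \eqref{action} is
\[
\V g=v\cdot\nabla g+\lambda g.
\]

\begin{lemma}\label{comm}
Let $g\geq0$ be bounded with bounded derivatives of all orders. Put $u_s=V_sg$, $\dot u=\partial_su$, $\cL=\partial_s-\frac12\Delta+2u$ and
\[
U=\V u+s\lambda\dot u+\tfrac{6-d}{4}\,s\,\partial_\gamma u+\tfrac14s^2\Delta\partial_\gamma u.
\]
Then $U_0=\V g$ and $\cL U=-R$, where
\begin{equation}\label{R}
\begin{split}
R&=\tfrac12s^2\big(\Delta u\,\partial_\gamma u+\partial_\gamma|\nabla u|^2\big)-s\,\partial_\gamma(u^2)\\
&=\operatorname{div}\Big(\tfrac12s^2\,\partial_\gamma u\,\nabla u+\big(\tfrac14s^2|\nabla u|^2-su^2\big)\gamma\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
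We have $\cL u=u^2$, and $\cL$ annihilates the first derivatives of $u$ in space and in time. Also $\Delta v=(1-d/2)\gamma$. Therefore
\begin{align*}
\cL(\V u)&=-\lambda\dot u-\tfrac{6-d}4\partial_\gamma u,&
\cL(s\lambda\dot u)&=\lambda\dot u-\tfrac12s\Delta\partial_\gamma u+s\,\partial_\gamma(u^2),\\
\cL(s\partial_\gamma u)&=\partial_\gamma u,&
\cL(\Delta\partial_\gamma u)&=-2\Delta u\,\partial_\gamma u-2\partial_\gamma|\nabla u|^2.
\end{align*}
Combining these gives the first line of \eqref{R}. The second follows from $\operatorname{div}(\partial_\gamma u\nabla u)=\Delta u\,\partial_\gamma u+\frac12\partial_\gamma|\nabla u|^2$.
\end{proof}

By \eqref{spine} and It\^o's formula, any smooth $W$ whose derivatives grow at most polynomially satisfies
\begin{equation}\label{FK}
\N_0\big[\ip{X_t}{W_0}\e^{-\ip{X_t}{g}}\big]=W_t(0)-\int_0^t\N_0\big[\ip{X_{t-s}}{(\cL W)_s}\e^{-\ip{X_t}{g}}\big]\dd s.
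\end{equation}

The second lemma bounds the contribution of one scale to this integral. Fix a non-zero $\mu\in\M_c(\R^2)$ and put $\ell_r=P_r\mu$. For bounded $f\geq0$, write $F_f=\e^{-\ip{X_4}{f}}$ and $u^r=V_{4-r}f$. We say that a functional $f\mapsto\Gamma(f)$ has \emph{size} at most $M$ if
\[
\Big|\sum_ic_i\Gamma(f_i)\Big|\leq M\,\mathrm{Var}_\mu\Big(\sum_ic_iF_{f_i}\Big)^{1/2}
\]
for all finite linear combinations. Size satisfies the triangle inequality, for sums and for integrals.

\begin{lemma}\label{window}
Let $j,k$ be multi-indices and $q_r=\partial^ju^r\,\partial^ku^r$. The following hold with $C$ depending only on $j$ and $k$.
\begin{description}
\item[(i)] If $\chi_r(x)$ is measurable and polynomially bounded, then $\int_1^3\E_\mu[\ip{X_r}{\chi_rq_r}F_f]\,\dd r$ has squared size at most $C\int_1^3\!\int\chi_r^2\,\ell_r\,\dd x\,\dd r$. The same is true with $\partial^ju^r$ in place of $q_r$.
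\item[(ii)] If $\theta_r$ is measurable with $|\theta_r|\leq1$, then $\int_1^3\theta_r\E_\mu[\ip{X_r}{\partial_iq_r}F_f]\,\dd r$ has squared size at most
\[
C\int_1^3\!\int\frac{\ell_r+|\nabla\ell_r|^2}{(1+\ell_r)^2}\,\dd x\,\dd r.
\]
\end{description}
\end{lemma}

\begin{proof}
We start with two observations.

First, $X_4$ is the sum of the atoms of a Poisson process with intensity $\mathsf n=\N_\mu(X_4\in\cdot\,,X_4\neq0)$. Put $e_f(Y)=1-\e^{-\ip{Y}{f}}$. For $m\geq1$ and $h\in L^2(\mathsf n)^{\otimes m}$, the multiple Wiener--It\^o integral $I_m(h)$ is centred, has variance at most $m!\|h\|^2$, and satisfies $\E_\mu[I_m(h)F_f]=(-1)^m\E_\mu[F_f]\,(h,e_f^{\otimes m})$; see \cite{LP}. Hence
\begin{equation}\label{chaos}
f\mapsto\E_\mu[F_f]\,(h,e_f^{\otimes m})\quad\text{has size at most }\sqrt{m!}\,\|h\|.
\end{equation}
This remains true for $h\in\mathcal H_1\otimes\dots\otimes\mathcal H_m$ whenever $L^2(\mathsf n)$ is mapped contractively into each Hilbert space $\mathcal H_i$ and $e_f$ stands for its image: apply the adjoint maps to $h$. One such space is $L^2(\N_\mu)$, where an excursion is understood to include its skeleton with horizon $4$. We shall combine \eqref{chaos} with the Palm formula
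\begin{equation}\label{palm}
\E_\mu[\ip{X_r}{\varphi}F_f]=\E_\mu[F_f]\;\N_\mu[\ip{X_r}{\varphi}F_f].
\end{equation}

Second, let $s\in[1,3]$. Under $\mathbf P_{y,s}$, give all particles the drift $2(x-y)$ between depths $1$ and $1/2$. This translates the cluster by $x-y$. The Girsanov density is
\[
\Xi_{x,y}=\exp\big(2(x-y)\cdot Z-2|x-y|^2L\big),
\]
where $L$ is the total length of the tree between these depths and $Z$ is the sum of the increments along it. Given the tree, $Z$ is centred Gaussian with covariance $LI$. Moreover $L\leq N/2$, where the number $N$ of particles at depth $1/2$ is geometric with mean at most $6$. So there is $\delta>0$ such that each derivative $\Xi^j_{x,y}=\partial_x^j\Xi_{x,y}$ is bounded in $L^2(\mathbf P_{y,s})$, uniformly for $|x-y|\leq\delta$. For such $x$ and $y$, and $s=4-r$,
\begin{equation}\label{girs}
\partial^ju^r(x)=s^{-1}\,\mathbf E_{y,s}\big[\Xi^j_{x,y}\,e_f(Y)\big].
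\end{equation}

\medskip\noindent{\bf (i)} Put $w=1-(4-r)u^r$, so that $\partial^jw(x)=\mathbf E_{x,4-r}[\Xi^j_{x,x}\e^{-\ip{Y}{f}}]$. Then $q_r$ is a linear combination, with bounded coefficients, of terms of the types $1$, $\partial^jw$ and $\partial^jw\,\partial^kw$. So is $\partial^ju^r$. Let $x_i$ be the positions of the skeleton at time $r$. Their Poisson property gives
\[
\N_\mu[\ip{X_r}{\varphi}F_f]=(4-r)\,\N_\mu\Big[\sum_i\varphi(x_i)\prod_{i'\neq i}w(x_{i'})\Big].
\]
It follows that the three types of term contribute $\N_\mu[KF_f]$ to $\int_1^3\N_\mu[\ip{X_r}{\chi_rq_r}F_f]\dd r$, where $K$ is respectively
\[
\int_1^3\ip{X_r}{\chi_r}\dd r,\qquad\int_1^3(4-r)\sum_i\chi_r(x_i)\,\Xi^j(i)\,\dd r,\qquad\sum_{o}(4-r_o)^2\chi_{r_o}(x_o)\,\Xi^j(o')\,\Xi^k(o'').
\]
Here $\Xi^j(i)$ is $\Xi^j_{x_i,x_i}$ evaluated on the subtree of particle $i$. The last sum runs over the branch points $o=(r_o,x_o)$ with $r_o\in[1,3]$, and $o',o''$ are the two children. For this sum we have used the compensation formula, the splitting rate being $1/(4-r)$.

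In each case $\N_\mu[K^2]\leq C\int_1^3\!\int\chi_r^2\ell_r$. For the first, use $\N_\mu[\ip{X_r}{\chi}^2]\leq2r\int\chi^2\ell_r$. For the other two, apply Cauchy--Schwarz to the sum, which has at most $N$ terms, and condition on the genealogical tree. The factors in each term are then independent, and the $\Xi$-factors have second moments bounded by a power of $N$. The factor $\chi_r^2$ integrates to a constant times $\int\chi_r^2\ell_r$. Finally, $N$ has all moments, and by compensation $\mathbf E[N^p\sum_o\varphi(r_o)]\leq C_p\int_1^3\varphi(r)\dd r$ for $\varphi\geq0$.

Let $K$ now be the combination which represents $q_r$. Taking $f=0$ gives $\N_\mu[K]=0$, so $\N_\mu[KF_f]=-(K,e_f)$. Now apply \eqref{palm}, and \eqref{chaos} with $m=1$.

\medskip\noindent{\bf (ii)} Put $\chi_r=\ell_r/(1+\ell_r)$. By (i), the part containing $(1-\chi_r)\partial_iq_r$ has squared size at most $C\iint\ell_r(1+\ell_r)^{-2}$. It remains to treat $\E_\mu[\ip{X_r}{\chi_r\partial_iq_r}F_f]$ for a fixed $r\in[1,3]$. By \eqref{spine}, Duhamel's formula and an integration by parts,
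\begin{equation}\label{duh}
\begin{split}
\N_\mu[\ip{X_r}{\chi_r\partial_iq_r}F_f]={}&-\int\partial_i(\chi_r\ell_r)\,q_r\,\dd x\\
&-2\int_0^r\dd r'\int\dd x\,\chi_r(x)\,\partial_iq_r(x)\,\N_\mu\big[\ip{X_{r'}}{u^{r'}p_{r-r'}(x-\cdot)}F_f\big].
\end{split}
\end{equation}
We express the two terms in the form \eqref{chaos}, with $m=2$ and $m=3$.

A skeleton started at depth $4$ has not split by time $r$ with probability $(4-r)/4\geq1/4$. Thus $\mathsf n\geq\frac1{16}\int\ell_r(y)Q_{y,4-r}\,\dd y$, and $L^2(\mathsf n)$ maps contractively into $\mathcal H=L^2(\frac1{16}\ell_r(y)\dd y\,\mathbf P_{y,4-r})$. Define elements of $\mathcal H$ by
\[
h^j_x=\frac{16}{(4-r)\bar\ell(x)}\mathbf 1_{\{|x-y|\leq\delta\}}\,\Xi^j_{x,y},\qquad\bar\ell(x)=\int_{|x-y|\leq\delta}\ell_r(y)\,\dd y.
\]
Since $p_r(y+z)+p_r(y-z)\geq2\e^{-|z|^2/2}p_r(y)$, we have $\bar\ell\geq\ell_r/C$. Together with \eqref{girs}, this gives
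\begin{equation}\label{h}
(h^j_x,e_f)=\partial^ju^r(x),\qquad\|h^j_x\|^2\leq\frac C{\ell_r(x)},\qquad h^j_x\perp h^j_{x'}\ \text{ if }|x-x'|>2\delta.
\end{equation}
Any family of vectors $G_x$ with this orthogonality property satisfies $\|\int G_x\dd x\|^2\leq C\int\|G_x\|^2\dd x$.

The first term of \eqref{duh} is the inner product of $e_f^{\otimes2}$ with $-\int\partial_i(\chi_r\ell_r)(x)\,h^j_x\otimes h^k_x\,\dd x$. The squared norm of this vector is at most
\[
C\int\frac{|\nabla(\chi_r\ell_r)|^2}{\ell_r^2}\leq4C\int\frac{|\nabla\ell_r|^2}{(1+\ell_r)^2}.
\]

For the second term, let $x_i$ be the positions of the skeleton at time $r'$, and put
\[
m_x=\sum_ip_{r-r'}(x-x_i)-\frac{P_{r-r'}X_{r'}(x)}{4-r'}\in L^2(\N_\mu).
\]
Given $X_{r'}$, this is a compensated Poisson integral. Hence
\[
(m_x,e_f)=\N_\mu\big[\ip{X_{r'}}{u^{r'}p_{r-r'}(x-\cdot)}F_f\big],\qquad\|m_x\|^2\leq\int\ell_{r'}(y)p_{r-r'}(x-y)^2\dd y\leq\frac{\ell_r(x)}{r-r'}.
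\]
The inner integral in \eqref{duh} is therefore a sum of two inner products of $e_f^{\otimes3}$ with vectors of the form $\int\chi_r(x)\,m_x\otimes h^{j'}_x\otimes h^{k'}_x\,\dd x$. By \eqref{h}, their squared norms are at most
\[
\frac C{r-r'}\int\frac{\chi_r^2}{\ell_r}=\frac C{r-r'}\int\frac{\ell_r}{(1+\ell_r)^2}.
\]
Since $(r-r')^{-1/2}$ is integrable in $r'$, the claim follows from \eqref{chaos}, \eqref{palm} and Cauchy--Schwarz in $r$.
\end{proof}

The third lemma says that these bounds are summable over scales. This is where the dimension matters.

\begin{lemma}\label{entropy}
With $\ell_\eps=P_\eps X_1$, put
\[
J(\eps)=\N_0\int\frac{\ell_\eps+\eps|\nabla\ell_\eps|^2}{(1+\ell_\eps)^2}\,\dd x.
\]
Then $\int_0^1J(\eps)\,\dd\eps/\eps<\infty$.
\end{lemma}

\begin{proof}
In the plane, Brownian scaling leaves densities unchanged, and its effects on $\N_0$ and on $\dd x$ cancel. Consequently
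\begin{equation}\label{scale}
\text{replacing $X_1$ by $X_t$ in the definition of $J(\eps)$ gives $J(\eps/t)$.}
\end{equation}
The same applies to $J_0(\eps)=\N_0\int\ell_{\eps/2}(1+\ell_\eps)^{-2}\dd x$.

Put $J_1(\eps)=\N_0\int|\nabla\ell_\eps|^2(1+\ell_\eps)^{-2}\dd x$. The heat equation gives
\[
\frac{\dd}{\dd\eps}\int\log(1+\ell_\eps)\,\dd x=\frac12\int\frac{|\nabla\ell_\eps|^2}{(1+\ell_\eps)^2}\,\dd x.
\]
Since $0\leq\N_0\int\log(1+\ell_\eps)\,\dd x\leq\N_0\ip{X_1}{1}=1$, we obtain $\int_0^1J_1(\eps)\dd\eps\leq2$.

Next, for fixed $x$, the process $P_{1-t}X_t(x)$, $1/2\leq t<1$, is a continuous martingale. Its quadratic variation grows at rate $2\ip{X_t}{p_{1-t}(x-\cdot)^2}=P_{(1-t)/2}X_t(x)/(2\pi(1-t))$. Apply It\^o's formula to $\log(1+\cdot)$, integrate over $x$, and use scaling. This gives
\[
\int_{1/2}^1J_0\Big(\frac{1-t}t\Big)\frac{\dd t}{4\pi(1-t)}\leq1,
\]
and so $\int_0^1J_0(\eps)\,\dd\eps/\eps<\infty$.

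Finally, $\ell_r\leq2\ell_\eps$ for $\eps/2\leq r\leq\eps$. Therefore
\[
\N_0\int\frac{\ell_\eps-\ell_{\eps/2}}{(1+\ell_\eps)^2}\,\dd x=\int_{\eps/2}^\eps\N_0\int\frac{\nabla\ell_r\cdot\nabla\ell_\eps}{(1+\ell_\eps)^3}\,\dd x\,\dd r\leq\int_{\eps/2}^\eps\big(J_1(r)+J_1(\eps)\big)\dd r.
\]
The right-hand side is integrable against $\dd\eps/\eps$ on $(0,1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{score}]
Let $\mathcal G$ be the set of smooth $g\geq0$ on $\C$ such that $|z|^{-4}g(1/z)$ extends smoothly to $z=0$. These are the smooth non-negative area densities on the Riemann sphere. So $\mathcal G$ is invariant under $g\mapsto|\phi'|^2g\circ\phi$ for M\"obius $\phi$. Let $\mathcal F$ be the space of finite sums $F(\nu)=\sum_ic_i\e^{-\ip{\nu}{g_i}}$ with $g_i\in\mathcal G$ and $F(0)=0$. Put
\[
\V F(\nu)=\frac{\dd}{\dd\theta}\Big|_{\theta=0}F(\phi_\theta\cdot\nu)=-\sum_ic_i\ip{\nu}{\V g_i}\e^{-\ip{\nu}{g_i}}.
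\]
We claim that
\begin{equation}\label{bound}
|Q[\V F]|\leq C\,Q[F^2]^{1/2},\qquad F\in\mathcal F.
\end{equation}

Choose a smooth function $\zeta(s)$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,1]$. By Lemma \ref{comm}, and \eqref{FK} with $W=\zeta U$,
\begin{equation}\label{main}
Q\big[\ip{Y}{\V g}\e^{-\ip{Y}{g}}\big]=\int_0^{1/2}\N_0\big[\ip{X_{1-s}}{\zeta R_s-\zeta'U_s}\e^{-\ip{X_1}{g}}\big]\dd s.
\end{equation}
Split the integral into the windows $s\in[2\tau,4\tau]$, where $\tau=2^{-n}$ and $n\geq3$. In such a window, the Markov property lets us replace $\e^{-\ip{X_1}{g}}$ by $\e^{-\ip{X_{1-\tau}}{V_\tau g}}$. Condition on $X_{1-5\tau}$. Rescale time and mass by $1/\tau$ and space by $1/\sqrt\tau$, so that the time interval $[1-5\tau,1-\tau]$ becomes $[0,4]$. We are then in the setting of Lemma \ref{window}, with $f=\tau V_\tau g(\sqrt\tau\,\cdot)$. Let $\eps_n^2$ be the $\N_0$-integral of the bound which that lemma gives for the squared size.

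For $n=3$, substitute $\dot u=\frac12\Delta u-u^2$ in $U$. Lemma \ref{window}(i) then gives $\eps_3<\infty$.

For $n\geq4$, only $R$ appears. By \eqref{R}, the rescaled contribution is $\sqrt\tau$ times a bounded combination of the functionals in Lemma \ref{window}(ii). Upon squaring, the factor $\tau$ cancels the rescaling of the area element. Writing $\ell=P_{r\tau}X_{1-5\tau}$ and using \eqref{scale}, we find
\[
\eps_n^2\leq C\int_1^3\N_0\int\frac{\ell+\tau|\nabla\ell|^2}{(1+\ell)^2}\,\dd x\,\dd r\leq C\int_1^3J\Big(\frac{r\tau}{1-5\tau}\Big)\dd r\leq C\int_\tau^{8\tau}J(\eps)\frac{\dd\eps}\eps.
\]
So $\sum_n\eps_n^2<\infty$ by Lemma \ref{entropy}.

The process $M_t=\sum_ic_i\e^{-\ip{X_t}{V_{1-t}g_i}}$ is a martingale under $\N_0$, and it vanishes when $X_t=0$. Thus $\N_0[M_t^2]$ is non-decreasing in $t$, with final value $Q[F^2]$. Take the linear combination of \eqref{main} with coefficients $c_i$ and apply Cauchy--Schwarz under $\N_0$ in each window. This gives
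\[
|Q[\V F]|\leq\sum_{n\geq3}\eps_n\big(\N_0[M^2_{1-\tau}]-\N_0[M^2_{1-5\tau}]\big)^{1/2}\leq\Big(3\,Q[F^2]\sum_{n\geq3}\eps_n^2\Big)^{1/2},
\]
because no point lies in more than three of the intervals $[\tau,5\tau]$. This proves \eqref{bound}.

By the Riesz representation theorem there is $S_v\in L^2(Q)$ with $Q[\V F]=Q[S_vF]$ on $\mathcal F$. We choose $S_v$ on a basis and extend it linearly in $v$. Applying this identity to $F(\phi_\theta\cdot\,)\in\mathcal F$ and integrating in $\theta$ gives
\[
Q[F(\phi_\theta\cdot Y)]=Q[F]+\int_0^\theta Q[S_v\,F(\phi_{\theta'}\cdot Y)]\,\dd\theta'.
\]
Laplace functionals with $g\in\mathcal G$ determine finite signed measures on $\M$. Hence the two sides of \eqref{ibp} differ by a multiple of $\delta_0$. Neither charges the zero measure, so they are equal.
\end{proof}

We record what will be needed later. The step from (i) to (ii) below is the familiar fact that finite Fisher information forces singular parts to be $o(\theta^2)$; cf.\ \cite{LC}. The \emph{jet} of a M\"obius map $\phi$ which is finite at $0$ is the triple $(p,q,\kappa)=(\phi(0),\phi'(0),\phi''(0)/\phi'(0))$, so that $\phi(z)=p+qz/(1-\kappa z/2)$.

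\begin{cor}\label{mob}
\begin{description}
\item[(i)] $H(\exp(v)\cdot Q,Q)\leq C|v|$.
\item[(ii)] Fix $M<\infty$. Suppose that $|v|\leq M\sqrt s$ and that one of $Q(E)$ and $(\exp(v)\cdot Q)(E)$ is at most $Ms^2$. Then the other is $o(s)$ as $s\downarrow0$, uniformly in $v$ and $E$.
\item[(iii)] Let $\phi$ and $\tilde\phi$ have jets $(p,q,\kappa)$ and $(\tilde p,\tilde q,\tilde\kappa)$, with $(q,\kappa)$ in a fixed compact subset of $(\C\setminus\{0\})\times\C$. Then, for $s\leq1$,
\[
H(\phi\cdot Q_{0,s},\tilde\phi\cdot Q_{0,s})\leq C\big(s^{-1/2}|p-\tilde p|+|q-\tilde q|+s^{1/2}|\kappa-\tilde\kappa|\big).
\]
\end{description}
\end{cor}

\begin{proof}
Put $m_E(\theta)=Q(\phi_\theta\cdot Y\in E)$. By \eqref{ibp} and Cauchy--Schwarz, $(m_E')^2\leq m_E\,Q[S_v^2;\phi_\theta\cdot Y\in E]$ for almost every $\theta$. Hence
\[
\Big(\sqrt{m_E(1)}-\sqrt{m_E(0)}\Big)^2\leq\frac14\int_0^1Q[S_v^2;\ \phi_\theta\cdot Y\in E]\,\dd\theta.
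\]
Summing over a finite partition gives (i).

In (ii), part (i) shows that $m_E(\theta)\leq Cs$ on $[0,1]$. The variables $S_v^2/|v|^2$ are dominated by a single integrable variable. So the right-hand side of the last display is $|v|^2o(1)=o(s)$, and (ii) follows.

For (iii), scale and translate so that $s=1$ and $p=0$. The first jet becomes $(0,q,\sqrt s\kappa)$, which stays in a compact set. If the two jets are not close, use $H\leq\sqrt2$. If they are close, then $\phi^{-1}\tilde\phi=\exp(v)$ with $|v|$ at most a constant times their distance, and (i) applies.
\end{proof}

\section{Straightening the skeleton: Proof of Theorems \ref{T1} and \ref{T2}(i)}\label{S5}

We first show that a small cluster of an isotropic diffusion is very close to a M\"obius image of a Brownian cluster. Let $\xi$ solve $\dd\xi=\sigma(\xi)\dd B+b(\xi)\dd t$ on $\C$, where $\sigma$ is a positive scalar function and our standing assumptions hold. Put $\kappa=\partial_1\sigma-\mathrm i\,\partial_2\sigma$, so that $\sigma(x+z)=\sigma(x)+\mathrm{Re}(\kappa(x)z)+O(|z|^2)$. Define
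\[
\phi_{x,s}(z)=x+sb(x)+\frac{\sigma(x)z}{1-\kappa(x)z/2},\qquad Q^*_{x,s}=\phi_{x,s}\cdot Q_{0,s}.
\]
Let $\bar Q_{x,s}$ be the law of $\sigma^2Y$ when $Y$ has law $Q^\xi_{x,s}$.

\begin{prop}\label{approx}
$H(\bar Q_{x,s},Q^*_{x,s})\leq Cs$ for all $x\in\C$ and $s\leq1$.
\end{prop}

\begin{proof}
Run a Brownian skeleton from the point $0$ at depth $s$ down to depth $s/2$. On the same tree, solve
\[
\dd\xi_t=\sigma(\xi_t)\e^{\mathrm i\vartheta_t}\dd B_t+b(\xi_t)\dd t,\qquad\vartheta_t=\mathrm{Im}(\kappa(x)B_t),\qquad\xi_0=x,
\]
along each line of descent. Adapted rotations preserve Brownian motion, so the result is a $\xi$-skeleton. Write $\sigma,\kappa,b$ for the values at $x$. We have $\xi_t=x+\sigma B_t+O(t)$ in every $L^p$. Substituting this into the equation, and using $\int_0^tB\,\dd B=B_t^2/2$ for complex Brownian motion, we get
\[
\sigma(\xi_t)\e^{\mathrm i\vartheta_t}=\sigma(1+\kappa B_t)+O(t),\qquad\xi_t=x+tb+\sigma\big(B_t+\tfrac12\kappa B_t^2\big)+O(t^{3/2})
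\]
in $L^2$, uniformly in $x$.

Let $z_i,y_i,\vartheta_i$ be the values of $B,\xi,\vartheta$ for the particles at depth $s/2$. Consider the M\"obius maps
\[
z\mapsto\phi_{y_i,s/2}(\e^{\mathrm i\vartheta_i}z)\qquad\text{and}\qquad z\mapsto\phi_{x,s}(z_i+z).
\]
The first sends $Q_{0,s/2}$ to $Q^*_{y_i,s/2}$, by rotation invariance. The second sends it to $\phi_{x,s}\cdot Q_{z_i,s/2}$. When $|\kappa z_i|\leq1$, their jets are
\begin{gather*}
\big(y_i+\tfrac s2b(y_i),\ \sigma(y_i)\e^{\mathrm i\vartheta_i},\ \kappa(y_i)\e^{\mathrm i\vartheta_i}\big),\\
\big(x+sb+\sigma(z_i+\tfrac12\kappa z_i^2)+O(|z_i|^3),\ \sigma(1+\kappa z_i)+O(|z_i|^2),\ \kappa+O(|z_i|)\big).
\end{gather*}
Given the tree, the three differences are $O(s^{3/2})$, $O(s)$ and $O(s^{1/2})$ in $L^2$. The event $|\kappa z_i|>1$ has probability $O(s^2)$. Now use Corollary \ref{mob}(iii), identity \eqref{skel}, and the convexity and subadditivity of $H^2$. The mean number of particles is $2$, so
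\begin{equation}\label{step}
H^2\Big(Q^*_{x,s},\ \mathbf E\big[Q^*_{y_1,s/2}*\dots*Q^*_{y_N,s/2}\big]\Big)\leq Cs^2.
\end{equation}

Let $Q^{(n)}$ be the law obtained by running the $\xi$-skeleton from $(x,s)$ down to depth $s_n=2^{-n}s$, attaching to each particle $y$ an independent measure with law $Q^*_{y,s_n}$, and summing. Then $Q^{(0)}=Q^*_{x,s}$. Applying \eqref{step} to each particle gives $H^2(Q^{(n)},Q^{(n+1)})\leq C2^ns_n^2=C2^{-n}s^2$. Hence $H(Q^{(0)},Q^{(n)})\leq Cs$ for all $n$.

It remains to show that $Q^{(n)}\to\bar Q_{x,s}$ weakly. Let $g\geq0$ be bounded and Lipschitz. The mass of a cluster of depth $s_n$ is exponential with mean $s_n$. Together with Lemma \ref{null}(iii), this shows that
\[
g_n(y):=s_n^{-1}Q^*_{y,s_n}\big[1-\e^{-\ip{Y}{g}}\big]\longrightarrow\sigma(y)^2g(y)
\]
uniformly in $y$. By \eqref{gf}, the Laplace functional of $Q^{(n)}$ at $g$ is $1-sV_{s-s_n}g_n(x)$. This tends to $1-sV_s(\sigma^2g)(x)$, which is the Laplace functional of $\bar Q_{x,s}$.
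\end{proof}

\begin{prop}\label{local}
Let $X$ be a normalised planar superdiffusion with motion $\xi$. Let $\Phi:D\to D'$ be a smooth diffeomorphism with $D\Phi\,a\,D\Phi^\top=\rho I$ on $D$, and put $T\nu=\Phi_*(\rho\nu)$. Then a Borel set $E\subset\M_c(D)$ is $\xi$-null if and only if $TE$ is null for super-Brownian motion.
\end{prop}

\begin{proof}
The map $T$ is an additive Borel isomorphism from $\M_c(D)$ to $\M_c(D')$. Extend it by $T\nu=0$ for other $\nu$, and recall that no null set contains $0$.

Fix a compact set $K\subset D$. By It\^o's formula, until $\xi$ leaves a compact neighbourhood of $K$ in $D$, the process $\Phi(\xi)$ is an isotropic diffusion with $\sigma^2=\rho\circ\Phi^{-1}$ and a smooth drift, which we again call $b$. Extend these coefficients to $\C$ so that Proposition \ref{approx} applies. Let $x\in K$ and $y=\Phi(x)$. By Lemma \ref{null}(iii), the two skeletons can be coupled so as to correspond under $\Phi$ with probability $1-O(s^3)$. Hence
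\begin{equation}\label{loc}
H(TQ^\xi_{x,s},\,Q^*_{y,s})\leq Cs,\qquad x\in K.
\end{equation}

Next, $\phi_{y,s}(\sqrt s\,z)=y+\sigma(y)\sqrt s\,\hat\phi(z)$, where
\[
\hat\phi(z)=\sqrt s\,\frac{b(y)}{\sigma(y)}+\frac z{1-\sqrt s\,\kappa(y)z/2}.
\]
For small $s$ we have $\hat\phi=\exp(v)$ with $|v|\leq C\sqrt s$. The similarity $z\mapsto y+\sigma(y)\sqrt s\,z$ sends the pair $(\exp(v)\cdot Q,\,Q)$ to the pair $(Q^*_{y,s},\,Q_{y,\rho(x)s})$.

Let $E'\subset\M$ be Borel. If $Q_{y,\rho(x)s}(E')=0$, then $Q^*_{y,s}(E')=o(s)$ by Corollary \ref{mob}(ii), and so $TQ^\xi_{x,s}(E')=o(s)$ by \eqref{loc}. Conversely, if $TQ^\xi_{x,s}(E')=0$, then $Q^*_{y,s}(E')\leq Cs^2$ by \eqref{loc}, and so $Q_{y,\rho(x)s}(E')=o(s)$ by Corollary \ref{mob}(ii). Both estimates are uniform in $x\in K$ and in $E'$. Thus \eqref{littleo} holds for $T$ and for $T^{-1}$, and Lemma \ref{glue} gives both implications.
\end{proof}

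\begin{proof}[Proof of Theorem \ref{T1}]
Part (i) is Proposition \ref{local} with $\xi$ a Brownian motion, $\Phi=\phi$ and $\rho=|\phi'|^2$.

For (ii), it is enough to show that
\[
\P_\mu(X_t\in\M_c(D),\,X_t|_O\in E)=0\quad\Longrightarrow\quad\P_\mu(X_t|_O\in E)=0.
\]
Indeed, we can then combine this statement, and the same one for $D'$ and $\phi(O)$, with (i).

Choose $\delta>0$ so that the closed $2\delta$-neighbourhood of $O$ lies in $D$. Let $X^{(s)}$ be the sum of the clusters of those particles at depth $s$ which lie within distance $\delta$ of $O$. By Lemma \ref{null}(i) and (ii), the law of $X^{(s)}$ vanishes on null sets. By Lemma \ref{null}(iii), with probability $1-O(s^2)$ the measure $X^{(s)}$ belongs to $\M_c(D)$ and agrees with $X_t$ on $O$. So $\P_\mu(X_t|_O\in E)=O(s^2)$, and we let $s\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Substituting $\tilde u=\beta u$ in \eqref{loglap} shows that $X/\beta$ is a superdiffusion with coefficients
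\[
a,\qquad b-a\nabla\log\beta,\qquad\alpha+\beta\big(\tfrac12\textstyle\sum a_{ij}\partial_i\partial_j+b\cdot\nabla\big)(1/\beta),\qquad1.
\]
This is the $h$-transform of Engl\"ander and Pinsky \cite{EnP}. By Dawson's Girsanov theorem, we may delete the bounded linear term without changing the null sets of $X_t/\beta$. The resulting process is normalised, and its states at positive times have compact support. Since $D\Phi\,a\,D\Phi^\top=\beta\rho I$, the claim follows from Proposition \ref{local} with $D=D'=\R^2$.
\end{proof}

\section{Recovering the ratio $a/\beta$: Proof of Theorem \ref{T2}(ii)}\label{S6}

If $A=A'$, we can use the same $\Phi$ and $\rho$ for both processes, and equivalence follows from part (i). For the converse we recover $A$ from the pair correlations of $X_t$.

We begin with two standard tools, stated in any dimension because they are used again in Section \ref{S7}. Let $X$ be super-Brownian motion started from a measure $\mu$ with bounded density. Let $M$ be its martingale measure, whose quadratic variation measure is $2X_t(\dd x)\dd t$. For a smooth, symmetric, compactly supported $f$ on $(\R^d)^m$, define
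\[
f^{(m)}_s=P_s^{\otimes m}f,\qquad f^{(j)}_s=j(j+1)\int_0^sP_{s-s'}^{\otimes j}\,\mathsf Df^{(j+1)}_{s'}\,\dd s',\qquad1\leq j<m,
\]
where $\mathsf D$ sets two variables equal and then symmetrises. It\^o's formula gives
\begin{equation}\label{ito}
\ip{X_1^{\otimes m}}{f}=\sum_{j=1}^m\Big\{\ip{\mu^{\otimes j}}{f^{(j)}_1}+j\int_0^1\!\!\int\ip{X_t^{\otimes(j-1)}}{f^{(j)}_{1-t}(x,\cdot)}\,M(\dd t,\dd x)\Big\}.
\end{equation}
If $f^{(1)}_s\to P_s\Gamma$ boundedly along a family of kernels, then the term with $j=1$ tends to $\ip{X_1}{\Gamma}$ in $L^2$.

The other terms are controlled by the bound
\begin{equation}\label{mom}
\E_\mu\int X_t(\dd x)\,(P_sX_t(x))^n\leq C_nG(s)^n,\qquad G(s)=1+\int_0^1(s+r)^{-d/2}\dd r,\qquad t\leq1.
\end{equation}
To see this, put $g=p_s(x-\cdot)$. The recursion for moments gives $\N_y[\ip{X_r}{g}^n]\leq C_nG(s)^{n-1}P_rg(y)$ for $r\leq1$. In the spine decomposition, given a spine ending at $x$, the $n$th cumulant of $\ip{X_t}{g}$ is therefore at most
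\[
C_nG(s)^{n-1}\Big(\ip{\mu}{P_tg}+2\int_0^t\|P_rg\|_\infty\dd r\Big)\leq C_n'G(s)^n.
\]

Now let $d=2$. Let $h(x,z)$ be smooth and compactly supported, with $\int h(x,z)\dd z=0$ for every $x$. Put
\[
\Lambda_\eps(h,\nu)=\eps^{-2}\iint h\Big(x,\frac{y-x}\eps\Big)\,\nu(\dd x)\nu(\dd y),\qquad\mathsf g_A(z)=-\frac{\log(z^\top A^{-1}z)}{2\pi\sqrt{\det A}}.
\]

\begin{lemma}\label{pair}
For every planar superdiffusion, as $\eps\downarrow0$,
\[
\Lambda_\eps(h,X_t)\longrightarrow\int X_t(\dd x)\int h(x,z)\,\mathsf g_{A(x)}(z)\,\dd z\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
First take $X$ as above and $t=1$. Apply \eqref{ito} to the symmetrisation $f$ of the kernel of $\Lambda_\eps$. With $s_\eps=s+\eps^2$, we have
\[
|f^{(2)}_s(x,y)|\leq C\eps s_\eps^{-1/2}\,p_{Cs_\eps}(x-y).
\]
For $s\leq\eps^2$ this follows from $|f(x,y)|\leq Cp_{\eps^2}(x-y)$. For $s\geq\eps^2$ it follows from $\int h(x,z)\dd z=0$ and the bound $|p_s(w-\eps z)-p_s(w)|\leq C\eps s^{-1/2}p_{2s}(w)$ for bounded $z$. By \eqref{mom}, the term with $j=2$ has second moment $O(\eps^2\log^3(1/\eps))$.

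Next, $\eps^2f^{(2)}_{\eps^2r}(x,x)$ is bounded by $C(1+r)^{-3/2}$, and it tends to $\int h(x,z)p_{2r}(z)\dd z$ uniformly in $x$. Hence $f_s^{(1)}\to P_s\Gamma$ boundedly, where
\[
\Gamma(x)=2\int_0^\infty\!\!\int h(x,z)p_{2r}(z)\,\dd z\,\dd r=-\frac1\pi\int h(x,z)\log|z|\,\dd z.
\]
This proves the lemma in the first case.

Convergence in probability is preserved by an equivalent change of law. So, by Theorem \ref{T2}(i), in the general case we may replace $X_t$ by $\nu=\rho^{-1}\Psi_*Y$, where $\Psi=\Phi^{-1}$ and $Y$ is the random measure just treated. Put $\tilde h(y,z)=\rho(\Psi y)^{-2}h(\Psi y,D\Psi(y)z)$. By Taylor's formula,
\[
|\Lambda_\eps(h,\nu)-\Lambda_\eps(\tilde h,Y)|\leq C\eps\ip{Y}{P_{\eps^2}Y},
\]
and this tends to $0$ in mean by \eqref{mom}. Apply the first case to $\tilde h$ and change variables. Since $|\det D\Phi|=\rho/\sqrt{\det A}$ and $|D\Phi\,z|^2=\rho\,z^\top A^{-1}z$, we obtain the stated limit.
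\end{proof}

The function $\mathsf g_A$, modulo additive constants, determines $A$. Indeed, its growth determines $\det A$, and its level sets determine $A$ up to a scalar.

Suppose that $A(x_0)\neq A'(x_0)$. Then there is a smooth compactly supported $h_0$ with integral zero such that $\int h_0\,(\mathsf g_{A(x)}-\mathsf g_{A'(x)})>0$ for all $x$ near $x_0$. Take $h(x,z)=\chi(x)h_0(z)$, where $\chi\geq0$ is supported near $x_0$ and $\chi(x_0)>0$. Along a subsequence, $\Lambda_\eps(h,\nu)$ converges almost surely under both laws, and the two limits differ whenever $\ip{\nu}{\chi}>0$. So the laws are mutually singular on $\{\ip{\nu}{\chi}>0\}$.

Countably many of the sets $\{\chi>0\}$ cover $\{A\neq A'\}$, which proves the singularity statement. Finally, $X_t$ charges any non-empty open set with positive probability. So the laws are not equivalent unless $A=A'$. \hfill$\square$

\section{A three-point anomaly: Proof of Theorem \ref{T3}}\label{S7}

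Let $d\geq3$. By Lemma \ref{null}(i), we may assume that $t=t'=1$ and that both initial states equal a measure $\mu$ with bounded density. We shall detect the remainder \eqref{R} with a cubic statistic, averaged over scales.

\begin{lemma}\label{cubic}
For $0<\eps\leq\eps_0$, let $f_\eps$ be a symmetric kernel of the form
\[
f_\eps(x_1,x_2,x_3)=\eps^{-5}\,\Theta\Big(\eps,x_1,\frac{x_2-x_1}\eps,\frac{x_3-x_1}\eps\Big),
\]
where $\Theta$ is smooth and compactly supported on $[0,\eps_0]\times\R^{3d}$, and $\Theta(0,x,-y,-z)=-\Theta(0,x,y,z)$. For $\xi\in(\R^d)^3$, put $\dot f_x(\xi)=\partial_\eps|_{\eps=0}\,[\eps^5f_\eps(x+\eps\xi_1,x+\eps\xi_2,x+\eps\xi_3)]$. Then
\[
\Gamma(x)=\lim_{t\to\infty}\N_0\ip{X_t^{\otimes3}}{\dot f_x}
\]
exists, and $\frac1n\sum_{i=1}^n\ip{X_1^{\otimes3}}{f_{2^{-i}\eps_0}}\to\ip{X_1}{\Gamma}$ in $L^2(\P_\mu)$.
\end{lemma}

\begin{proof}
Apply \eqref{ito} to $f=f_\eps$, and write $s_\eps=s+\eps^2$ for $s\leq1$. We claim that
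\begin{equation}\label{f23}
\begin{split}
|f_s^{(3)}(x,y,z)|&\leq C\eps^{2d-5}\,p_{Cs_\eps}(x-y)\,p_{Cs_\eps}(x-z),\\
|f_s^{(2)}(x,y)|&\leq C\eps^{d-2}s_\eps^{-1/2}\,p_{Cs_\eps}(x-y).
\end{split}
\end{equation}
The first bound holds at $s=0$, and follows for $s>0$ by Gaussian convolution. It implies the second when $s\leq\eps^2$. For $s\geq\eps^2$, note that $f_s^{(2)}$ is the symmetrisation of
\[
6\int_0^s\dd s'\int f(\xi)\,p_{2s'}(\xi_1-\xi_2)\,p_{s-s'/2}\big(\tfrac12(\xi_1+\xi_2)-x\big)\,p_s(\xi_3-y)\,\dd\xi.
\]
Replace the first argument of $\Theta$ by $0$, and replace $\frac12(\xi_1+\xi_2)$ and $\xi_3$ by $\xi_1$ in the last two kernels. The integral then vanishes, because $\Theta(0,x,\cdot,\cdot)$ is odd. The error is at most
\[
C\eps^{-5}\cdot\frac\eps{\sqrt s}\cdot\eps^d\,p_{Cs}(x-y)\int_{|w|\leq C\eps}\int_0^\infty p_{2s'}(w)\,\dd s'\,\dd w.
\]
The double integral is $O(\eps^2)$ since $d\geq3$. This proves \eqref{f23}.

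Here $G(s)\leq Cs^{1-d/2}$ for bounded $s$. By \eqref{mom} and \eqref{f23}, the integrands with $j=2,3$ in \eqref{ito} have norm at most $C\eps/s_\eps$ in $L^2(\P_\mu(\dd\omega)X_{1-s}(\dd x))$. Summed over $\eps=2^{-i}\eps_0$, $i\leq n$, these norms are at most $C(s+4^{-n}\eps_0^2)^{-1/2}$. The corresponding stochastic integrals therefore have total variance $O(n)$. The initial terms with $j=2,3$ are $O(\eps)$. So only $j=1$ contributes to the average.

For $0<r_2<r_1$, let $\xi$ be the centred Gaussian triple for which $\xi_1-\xi_2$, $\frac12(\xi_1+\xi_2)$ and $\xi_3$ are independent, with covariances $2r_2I$, $(r_1-r_2/2)I$ and $r_1I$. By scaling,
\begin{gather*}
f^{(1)}_s=12\iint_{0<r_2<r_1<s/\eps^2}P_{s-\eps^2r_1}\Gamma_{\eps,r_1,r_2}\,\dd r_2\,\dd r_1,\\
\Gamma_{\eps,r_1,r_2}(x)=\eps^{-1}\E\,\Theta(\eps,x+\eps\xi_1,\xi_2-\xi_1,\xi_3-\xi_1).
\end{gather*}
The expectation vanishes at $\eps=0$, so $\Gamma_{\eps,r_1,r_2}(x)\to\E\dot f_x(\xi)$ uniformly in $x$.

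To dominate this, choose a convex combination $\eta$ of $\frac12(\xi_1+\xi_2)$ and $\xi_3$ which is independent of the differences $\xi_i-\xi_j$. Then $\E\,\Theta(0,x+\eps\eta,\xi_2-\xi_1,\xi_3-\xi_1)=0$. Moreover, $|\xi_1-\eta|$ is bounded when the differences are bounded. Hence
\[
|\Gamma_{\eps,r_1,r_2}|\leq C\,\P\big(|\xi_2-\xi_1|+|\xi_3-\xi_1|\leq C\big)\leq C(1+r_1)^{-d/2}(1+r_2)^{-d/2},
\]
which is integrable. Thus $f_s^{(1)}\to P_s\Gamma$ boundedly, with $\Gamma(x)=12\iint_{r_2<r_1}\E\dot f_x(\xi)\,\dd r_2\,\dd r_1$.

Finally, the same integral restricted to $r_1<t$ equals $\N_0\ip{X_t^{\otimes3}}{\dot f_x}$. Indeed, the third moment formula only adds an independent centred shift, common to the three points, and $\dot f_x$ is an affine function of such a shift.
\end{proof}

Let $h$ be a real, smooth function on $(\R^d)^3$ which is symmetric, odd, translation invariant, and compactly supported modulo translations. For $\gamma\in\R^d$, consider the vector field $v(x)=\frac12(\gamma\cdot x)x-\frac14|x|^2\gamma$, for which $\lambda(x)=\gamma\cdot x$. Let $\V_\gamma h$ be the sum of the actions of $\V$ on the three variables of $h$.

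\begin{lemma}\label{anomaly}
There is $\mathbf a(h)\in\R^d$ such that $\N_0\ip{X_t^{\otimes3}}{\V_\gamma h}\to\gamma\cdot\mathbf a(h)$ as $t\to\infty$. Every vector in $\R^d$ equals $\mathbf a(h)$ for some $h$.
\end{lemma}

\begin{proof}
First replace $h$ by $\exp(\mathrm i\sum_jk_j\cdot x_j)$, where $k_1+k_2+k_3=0$ and all $k_j\neq0$. Put $n_j=|k_j|^2$ and $\Sigma=n_1+n_2+n_3$. The quantity we want is the coefficient of $z_1z_2z_3$ in $\N_0[\ip{X_t}{\V g}\e^{-\ip{X_t}{g}}]$ for $g=\sum_jz_j\e^{\mathrm ik_j\cdot x}$. We compute it from \eqref{spine} and from \eqref{FK} with $W=U$. By multilinearity, these identities remain valid for the Taylor coefficients when $g$ is complex.

The coefficient of $z_j$ in $u_s$ is $\e^{\mathrm ik_j\cdot x-sn_j/2}$, and the coefficient of $z_1z_2z_3$ does not depend on $x$. Since $v(0)=0$ and $\lambda(0)=0$, the term $U_t(0)$ contributes nothing. The coefficient of $z_1z_2z_3$ in $R$ vanishes too, being the divergence of a constant. The coefficient of $z_1z_2$ in $R_s$ is
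\[
\mathrm i\gamma\cdot\Big\{\tfrac12s^2\big((2n_3-\Sigma)k_3-n_1k_2-n_2k_1\big)+2sk_3\Big\}\,\e^{-\mathrm ik_3\cdot x-s(n_1+n_2)/2}.
\]
It is paired with the coefficient of $z_3$ in the exponential in \eqref{spine}. This replaces $\e^{-\mathrm ik_3\cdot x}$ by $-2\int_s^t\e^{-rn_3+sn_3/2}\dd r$, which tends to $-2\e^{-sn_3/2}/n_3$. Integrate over $s$, sum over the cyclic permutations of the indices, and use $\sum_jk_j=0$. The limit is
\begin{equation}\label{symbol}
\frac{16\,\mathrm i}{\Sigma^3}\;\gamma\cdot\sum_{\rm cyc}\frac{n_1k_2+n_2k_1}{n_3}.
\end{equation}

For all $t$, these expressions are bounded by $C|\gamma|\Sigma^{-3/2}\sum_jn_j^{-1}$. This is locally integrable on $\{\sum_jk_j=0\}\cong\R^{2d}$, because $d\geq3$. Fourier inversion and dominated convergence give the first assertion.

The symbol \eqref{symbol} is odd and symmetric. When $n_1=n_2$, the cyclic sum equals $(2-n_1/n_3-n_3/n_1)k_3$, so the symbol is not identically zero. Hence $\mathbf a(h)\neq0$ for some $h$. Rotating $h$ and multiplying it by scalars gives every vector.
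\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\chi\geq0$ be smooth with compact support in $\R^d\setminus\{\phi(\infty)\}$. Write $\bar x$ for the barycentre of $x_1,x_2,x_3$, and put
\[
f_\eps=\eps^{-5}\chi(\bar x)\,h(x_1/\eps,x_2/\eps,x_3/\eps),\qquad f^\phi_\eps=f_\eps(\phi(x_1),\phi(x_2),\phi(x_3))\prod_j|\phi'(x_j)|^2.
\]
Then $\ip{(\phi\cdot X_1)^{\otimes3}}{f_\eps}=\ip{X_1^{\otimes3}}{f^\phi_\eps}$. Both families satisfy the hypotheses of Lemma \ref{cubic} for small $\eps_0$. Denote their limit functions by $\Gamma$ and $\Gamma^\phi$.

We have $\dot f_y(\xi)=(\nabla\chi(y)\cdot\bar\xi)\,h(\xi)$. Fix $x$, and put $y=\phi(x)$ and $\xi'_j=D\phi(x)\xi_j$. Since $\phi$ is a M\"obius map,
\[
\phi(x+\eps\xi_j)=y+\eps\xi'_j+\eps^2v(\xi'_j)+O(\eps^3),\qquad|\phi'(x+\eps\xi_j)|^2=|\phi'(x)|^2\big(1+\eps\gamma\cdot\xi'_j+O(\eps^2)\big).
\]
Here $v$ is the field introduced before Lemma \ref{anomaly}, with
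\[
\gamma=\gamma(y)=\nabla_y\log|\phi'(\phi^{-1}(y))|^2=\frac{4(y-\phi(\infty))}{|y-\phi(\infty)|^2}\neq0.
\]
It follows that
\[
\dot f^\phi_x(\xi)=|\phi'(x)|^6\big(\dot f_y+\chi(y)\V_{\gamma(y)}h\big)(\xi').
\]
The similarity $D\phi(x)$ sends $\N_0(X_t\in\cdot)$ to $|\phi'(x)|^2\,\N_0(X_{|\phi'(x)|^2t}\in\cdot)$. So Lemma \ref{anomaly} gives
\[
\Gamma^\phi(x)=|\phi'(x)|^2\big(\Gamma(y)+\chi(y)\,\gamma(y)\cdot\mathbf a(h)\big).
\]

By Lemma \ref{cubic}, the statistic
\[
\frac1n\sum_{i=1}^n\ip{\nu^{\otimes3}}{f_{2^{-i}\eps_0}}-\ip{\nu}{\Gamma}
\]
therefore tends in probability to $0$ when $\nu=X_1$, and to $\ip{\nu}{\chi\,\gamma\cdot\mathbf a(h)}$ when $\nu=\phi\cdot X_1$. Given $y_0\neq\phi(\infty)$, choose $h$ with $\mathbf a(h)=\gamma(y_0)$. Choose $\chi$ with $\chi(y_0)>0$ and with support so close to $y_0$ that $\gamma\cdot\mathbf a(h)>0$ on it. As in Section \ref{S6}, the two laws are mutually singular on $\{\ip{\nu}{\chi}>0\}$. Countably many of the sets $\{\chi>0\}$ cover $\R^d\setminus\{\phi(\infty)\}$, and neither random measure charges $\phi(\infty)$. This proves the statement for the measures.

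By \cite{DP}, $X_1$ is almost surely a fixed multiple of the Hausdorff measure on its support with gauge $r^2\log\log(1/r)$. This gauge is regularly varying of index $2$, so the same is true of $\phi\cdot X_1$, with the same constant. In both cases the measure is recovered from its support by the same rule. Hence the laws of the supports are mutually singular as well.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} L. Ahlfors and L. Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} 72 (1960), 385--404.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.
\bibitem{Daw} D. A. Dawson. Geostochastic calculus. \emph{Canad. J. Statist.} 6 (1978), 143--168.
\bibitem{DIP} D. A. Dawson, I. Iscoe and E. A. Perkins. Super-Brownian motion: path properties and hitting probabilities. \emph{Probab. Theory Related Fields} 83 (1989), 135--205.
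\bibitem{DP} D. A. Dawson and E. A. Perkins. Historical processes. \emph{Mem. Amer. Math. Soc.} 93 (1991), no. 454.
\bibitem{DLG} T. Duquesne and J.-F. Le Gall. Random trees, L\'evy processes and spatial branching processes. \emph{Ast\'erisque} 281 (2002).
\bibitem{EFK} N. Eisenbaum, M. Foondun and D. Khoshnevisan. Dynkin's isomorphism theorem and the stochastic heat equation. arXiv:0907.1316.
\bibitem{EnP} J. Engl\"ander and R. G. Pinsky. On the construction and support properties of measure-valued diffusions on $D\subseteq\R^d$ with spatially dependent branching. \emph{Ann. Probab.} 27 (1999), 684--730.
\bibitem{EW} A. M. Etheridge and D. R. E. Williams. A decomposition of the $(1+\beta)$-superprocess conditioned on survival. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 133 (2003), 829--847.
\bibitem{EP} S. N. Evans and E. Perkins. Absolute continuity results for superprocesses with some applications. \emph{Trans. Amer. Math. Soc.} 325 (1991), 661--681.
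\bibitem{FFK1} D. Fekete, J. Fontbona and A. E. Kyprianou. Skeletal stochastic differential equations for continuous-state branching processes. \emph{J. Appl. Probab.} 56 (2019), 1122--1150.
\bibitem{FFK2} D. Fekete, J. Fontbona and A. E. Kyprianou. Skeletal stochastic differential equations for superprocesses. \emph{J. Appl. Probab.} 57 (2020), 1111--1134.
\bibitem{LP} G. Last and M. D. Penrose. Poisson process Fock space representation, chaos expansion and covariance inequalities. \emph{Probab. Theory Related Fields} 150 (2011), 663--690.
\bibitem{LC} L. Le Cam. \emph{Asymptotic Methods in Statistical Decision Theory}. Springer, 1986.
\bibitem{LG} J.-F. Le Gall. \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.
\bibitem{LGP} J.-F. Le Gall and E. A. Perkins. The Hausdorff measure of the support of two-dimensional super-Brownian motion. \emph{Ann. Probab.} 23 (1995), 1719--1747.
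\bibitem{MRS} J. C. Mattingly, M. Romito and L. Su. The Gaussian structure of the singular stochastic Burgers equation. arXiv:2104.07492.
\bibitem{MS} J. C. Mattingly and T. M. Suidan. The small scales of the stochastic Navier--Stokes equations under rough forcing. \emph{J. Stat. Phys.} 118 (2005), 343--364.
\bibitem{Per} E. Perkins. Dawson--Watanabe superprocesses and measure-valued diffusions. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. 1781. Springer, 2002.
\bibitem{PS} E. Perkins and D. S\'enizergues. Total disconnectedness and percolation for the supports of super-tree random measures. arXiv:2409.11841.
\end{thebibliography}

\end{document}
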